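\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathtools,parskip}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\pr}[1]{\mathbf{Pr}\left[#1\right]}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\vlo}{\V^{\mathrm{lo}}}
\newcommand{\vmid}{\V^{\mathrm{mid}}}
\newcommand{\vhi}{\V^{\mathrm{hi}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\vt}{\,|\,}
\newcommand{\tF}{\widetilde{F}}
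\newcommand{\eps}{\epsilon}
\newcommand{\re}{\operatorname{Re}}

\title{Multi-time path densities in discrete polynuclear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We observe discrete polynuclear growth, or geometric last-passage percolation, on $p$ spatial
windows at $p$ different times. The probability that the profiles equal prescribed lattice paths is
expressed as a $(p-1)$-fold contour integral of a derivative of a Fredholm determinant.
Under KPZ scaling we prove a local limit theorem on path space. The ratio of this probability to its
counterpart for independent random walks is within $O(T^{-1/3}\log T)$ of an explicit functional,
uniformly over bounded paths. The functional is the joint density, with respect to Wiener measure, of the
KPZ fixed point at $p$ times. Windows of one site give a local form of the multi-time limit
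theorem of Johansson and Rahman.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $0<q<1$ and attach to the sites $(m,n)$, $m,n\geq 1$, independent weights with
$\pr{\omega(m,n)=j}=(1-q)q^j$ for $j\geq 0$. The growth function is
\begin{equation}\label{growth}
\bG(m,n)=\max\{\bG(m-1,n),\bG(m,n-1)\}+\omega(m,n),
\end{equation}
where $\bG(m,0)=-\infty$ and the initial profile $\bG(0,\cdot)$ is nondecreasing.
The profile $\bG(0,\cdot)\equiv 0$ is called the narrow wedge.

For the narrow wedge, Johansson and Rahman \cite[Theorem 1]{JR} found the large $T$ limit of
\begin{equation}\label{cdf}
\pr{\bG(m_1,n_1)<a_1,\ldots,\bG(m_p,n_p)<a_p}
\end{equation}
under Kardar-Parisi-Zhang (KPZ) scaling. There $m_k$ and $n_k$ are within $O(T^{2/3})$ of $t_kT$, and heights
are measured on the scale $T^{1/3}$. Their theorem observes one site at each time and concerns a
distribution function. We observe a whole window of order $T^{2/3}$ sites at each time, and we
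determine the probability of each individual outcome:
\begin{equation}\label{pinned}
Pr=\pr{\bG(m_k,n)=g_k(n)\ \text{ for } n_k^-\leq n\leq n_k^+,\ 1\leq k\leq p}.
\end{equation}

Theorem \ref{thm:2} is an exact formula for \eqref{pinned}. Theorem \ref{thm:1} gives its asymptotics
under KPZ scaling, with a relative normalization and an error bound that require no regularity of the paths $g_k$.
The initial profile may be any bounded profile on a window of the same scale. The limit is an explicit
multi-time density for the KPZ fixed point.

\paragraph{\textbf{Multi-time distributions and Brownian densities}}
The two-time limit of \eqref{cdf} is due to Johansson \cite{JoTwo}. Baik and Liu \cite{BaLi} obtained multi-time
formulas for periodic TASEP, and Liu \cite{Liu} for TASEP on the line, with equal times allowed.
Rahman \cite{Rah} simplified the kernel of \cite{JR}. Liao and Liu \cite{LL} found the finite-dimensional
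space-time distributions of the KPZ fixed point for compactly supported initial data. All of these are
distribution functions at finitely many points, and each further point costs a further contour integral.
In our formula the number of integrals depends only on the number of times.

At a single time, the probability of lying below a curve is a Fredholm determinant built from Brownian hitting
probabilities \cite{CQR,MQR}. The profile is known to be locally absolutely continuous with respect to Brownian
motion \cite{CH,SV}; see \cite{Da,TS} for finer results on this comparison. We are not aware of an earlier formula
for the joint density of profiles at several times, or of a local limit theorem for them.

\paragraph{\textbf{Additional remarks}}
Several ingredients come from earlier work. The determinantal structure of the Markov chain $\bG(m,\cdot)$ goes back to
\cite{Warr,JoMar}. Counting particles below a level by an auxiliary contour integral is an idea of \cite{JoTwo,JR}.
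Kernels on nested contours appear in \cite{Liu}, and the part of our kernel that encodes the initial profile plays the
role of the characteristic function of \cite{LL}. The new steps are an operator that pins an entire window
(Lemma \ref{lem:pin}) and its reformulation in terms of lattice paths that avoid the window (Lemma \ref{lem:scatter}).

The result has limits. The initial profile is compactly supported, and the error bound is uniform only over
bounded paths. We do not prove that the logarithm in the bound is needed. Probabilities of barrier events at several times
come out as Wiener integrals of our density, not as single determinants.

\section{Statement of results}

\subsection{Some notation and conventions}
Put $r=\sqrt q$ and $w_c=1-r$. We use the constants of \cite{JR},
\[
c_1=q^{-\frac16}(1+r)^{\frac23},\qquad c_2=\frac{2r}{1-r},\qquad c_3=\frac{q^{\frac16}(1+r)^{\frac13}}{1-r},
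\qquad\text{and we set}\quad \sigma=c_3T^{\frac13}.
\]
The symbol $\oint$ includes the factor $1/(2\pi \mathrm{i})$, and closed contours are counterclockwise.
Fredholm determinants on contours are defined by their series, with the measure $dw/(2\pi\mathrm i)$.

\paragraph{\textbf{Windows}}
Let $0=m_0<m_1<\cdots<m_p$. For $0\leq k\leq p$, let $g_k$ be a nondecreasing integer-valued function on the integers
of $[n_k^-,n_k^+]$, where $n_0^-=0$ and $n_k^-\geq 1$ for $k\geq1$. The window $k=0$ specifies the initial profile:
\[
\bG(0,n)=g_0(\min\{n,n_0^+\}).
\]
The narrow wedge is the case $n_0^+=0$, $g_0(0)=0$. Let
\[
\mathsf p(g_k)=(1-r)^{n_k^+-n_k^-}\,r^{g_k(n_k^+)-g_k(n_k^-)}.
\]
This is the probability that a random walk with geometric steps of parameter $r$ has the same increments as $g_k$.

We identify $g_k$ with the up-right lattice path in the $(n,y)$-plane whose horizontal steps are
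$(n-1,g_k(n))\to(n,g_k(n))$ for $n_k^-\leq n\leq n_k^+$, and which begins and ends with such a step.

\paragraph{\textbf{Rescaling}}
In column $m$, the point $(n,y)$ is given the coordinates
\begin{equation}\label{scaling}
t=\frac mT,\qquad \xi=\frac{y-c_2(n+m)/2}{\sigma},\qquad x=\frac{n-m+(1-r)\sigma\xi}{2c_1T^{2/3}}.
\end{equation}
For bounded $\xi$, the coordinate $x$ differs from the usual one, $(n-m)/(2c_1T^{2/3})$, by $O(T^{-1/3})$.
The correction makes $x$ an increasing function of $n+y$. Hence \eqref{scaling} maps the $k$-th lattice path to the graph of
a continuous function $\bar g_k$ on a compact interval. We put $t_k=m_k/T$.

\subsection{Statement of main theorem}
Let $0=t_0<t_1<\cdots<t_p$. For $0\leq k\leq p$, let $h_k$ be a continuous function on an interval $I_k=[x_k,x_k+L_k]$
with $L_k\geq 0$. Write $\hat h_k(s)=h_k(x_k+s)-h_k(x_k)$ and
\[
\G_k(w)=\exp\{t_kw^3/3-x_kw^2-h_k(x_k)w\}.
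\]
Let $B$ be a Brownian motion with $B(0)=0$ and $\E B(s)^2=2s$. Define
\begin{gather*}
\mu_k^-=\min_{[0,L_k]}(\hat h_k-B),\qquad \mu_k^+=\max_{[0,L_k]}(\hat h_k-B),\\
\chi_k^\pm(w',w)=\E\exp\{-L_kw^2-B(L_k)w+(w'-w)\mu_k^\pm\},\qquad b_k(w)=\exp\{-L_kw^2-\hat h_k(L_k)w\}.
\end{gather*}

\begin{defn}\label{def:K}
For $1\leq k\leq p$ let $\Sigma_k^-=\{k-p-1+se^{\pm2\pi\mathrm i/3}:s\geq0\}$, oriented upwards.
For $0\leq k<p$ let $\Sigma_k^+=\{k+1+se^{\pm\pi\mathrm i/3}:s\geq0\}$, oriented downwards.
Given $\theta_1,\ldots,\theta_{p-1}\in\C\setminus 0$ and $\eps_1,\ldots,\eps_p\in\C$, set $\theta_0=\eps_0=0$, $\theta_p^{-1}=0$ and
\[
S_l(w',w)=\begin{dcases}
\frac{\chi_l^-(w',w)-\theta_l^{-1}\chi_l^+(w',w)}{w-w'}-\eps_l\,b_l(w), & w'\in\Sigma_l^-,\\
\frac{\theta_l\chi_l^-(w',w)-\chi_l^+(w',w)}{w-w'}-\theta_l\eps_l\,b_l(w), & w'\in\Sigma_l^+.
\end{dcases}
\]
Define a kernel on the union of these contours by setting, for $w'\in\Sigma_l^\pm$,
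\begin{equation}\label{K}
K(w,w')=\frac{\G_l(w)}{\G_k(w)}\,S_l(w',w)\times
\begin{cases}-1,& w\in\Sigma_k^-,\ l<k,\\ +1,& w\in\Sigma_k^+,\ l>k,\end{cases}
\end{equation}
and $K(w,w')=0$ in the remaining cases. Finally, with integrals over the unit circle, let
\begin{equation}\label{rho}
\rho(h_0;h_1,\ldots,h_p)=\oint\frac{d\theta_1}{\theta_1}\cdots\oint\frac{d\theta_{p-1}}{\theta_{p-1}}\;
\partial_{\eps_1}\cdots\partial_{\eps_p}\det(I-K).
\end{equation}
\end{defn}
Each $\eps_l$ multiplies a kernel of rank one, so the determinant is affine in it. The derivative in \eqref{rho}
is therefore a finite difference over $\eps\in\{0,1\}^p$.

Let $\mathcal L$ be the directed landscape \cite{DOV}. The KPZ fixed point started from $h_0$ is
$\mathfrak h(y,t)=\max_{x\in I_0}\{h_0(x)+\mathcal L(x,0;y,t)\}$. Let $\mathsf W_I$ be the measure on $C(I)$ under which the value
at the left endpoint has Lebesgue measure and the increments are those of $B$.

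\begin{thm}\label{thm:1}
Fix $q\in(0,1)$ and $p\geq1$.

\textup{(i)} For every $R\geq 1$ there are $C$ and $T_0$ such that the following holds for $T\geq T_0$. If
$t_k-t_{k-1}\geq1/R$ for all $k$, $t_p\leq R$, and the graphs of $\bar g_0,\ldots,\bar g_p$ lie in $[-R,R]^2$, then the probability
\eqref{pinned} satisfies
\[
\left|\frac{\sigma^p\,Pr}{\mathsf p(g_1)\cdots\mathsf p(g_p)}-\rho(\bar g_0;\bar g_1,\ldots,\bar g_p)\right|\leq C\,T^{-1/3}\log T.
\]

\textup{(ii)} For all times, compact intervals and continuous $h_0$ as above, the law of
$\big(\mathfrak h(\cdot,t_k)|_{I_k}\big)_{1\leq k\leq p}$ has the continuous density $\rho(h_0;\,\cdot\,)$ with respect to
$\mathsf W_{I_1}\otimes\cdots\otimes\mathsf W_{I_p}$.
\end{thm}

\subsection{A discussion of results}

\paragraph{\textbf{One site at each time}}
If $L_k=0$, then $\chi_k^\pm=b_k=1$ and the kernel is elementary. For windows of one site, part (i) reads
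\[
\sigma^p\,\pr{\bG(m_k,n_k)=a_k,\ 1\leq k\leq p}=\rho+O(T^{-1/3}\log T),
\]
and $\rho$ integrates to one by part (ii). Summing over the $a_k$ recovers the convergence of \eqref{cdf}, and shows that
the law in \cite[Theorem 1]{JR} has density $\rho$ after its variables are matched with \eqref{scaling}.
By Scheff\'e's lemma the convergence holds in total variation once each lattice value is spread uniformly over its cell.

\paragraph{\textbf{Arbitrary events}}
Fix the windows and $g_0$. The measure $\sigma^{-p}\prod_k\mathsf p(g_k)$ gives mass $O(1)$ to the set of paths allowed in part (i).
So on that set the law of the $p$ profiles is within $O(T^{-1/3}\log T)$, in total variation, of the measure that weights independent
random walks by $\rho$. The bound covers all events, including those that depend on the profiles at the lattice scale.

\section{Discrete considerations: joint law of the profiles}\label{sec:discrete}

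Adding one constant to all the $g_k$ changes neither \eqref{pinned} nor the kernel in Theorem \ref{thm:2} below, so we assume $g_k\geq0$.
Fix $N\geq\max_kn_k^+$. Then $\vec\bG(m)=(\bG(m,1),\ldots,\bG(m,N))$ is a Markov chain on
$\W_N=\{x\in\Z^N:x_1\leq\cdots\leq x_N\}$.

\subsection{Markov transition rule}
For $v=(n,y)\in\Z^2$ write $|v|=n+y$ and $M_v(z)=z^n(1-z)^y$. Let
\[
W(z)=\frac{(1-q)(1-z)}{1-q-z}.
\]
We work with rational functions $F$ whose finite poles lie in $\{1-q,1\}$, and $\deg F$ is the order of growth at infinity.
Let $\gamma^-$ be a contour around $0$, and $\gamma^+$ a contour around $1-q$ and $1$, with disjoint interiors. Put
\[
\alpha_F(v)=\oint_{\gamma^-}\frac{F(z)}{M_v(z)}\frac{dz}{z(1-z)},\qquad
\beta_F(v)=-\oint_{\gamma^+}\frac{F(z)}{M_v(z)}\frac{dz}{z(1-z)},\qquad u_F=\beta_F-\alpha_F.
\]
All three functions obey Pascal's rule $u(n,y)=u(n-1,y)+u(n,y-1)$. As $-u_F$ is the integral over a large circle,
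\begin{align}
&u_F(v)=0\quad\text{if }\deg F\leq|v|,\label{Va}\\
&u_F(n,y)=0\quad\text{if $F$ is a polynomial divisible by }z^{n+1}(1-z)^{y+1},\label{Vb}\\
&u_{M_{(n+1,y)}}(n,y)=1,\qquad u_{M_{(n,y')}}(n,y)=-1\quad\text{for }y'>y.\label{Vc}
\end{align}
For an $N$-tuple $F=(F_1,\ldots,F_N)$ and $x\in\Z^N$, define
\[
\Psi[F](x)=\det\big[u_{F_s}(j-1,x_j)\big]_{1\leq j,s\leq N}.
\]
Operators act on a tuple entry by entry. The next lemma is a version of the transition rule of \cite{Warr,JoMar}.

\begin{lem}\label{lem:markov}
For $x\in\W_N$ we have $\E\big[\Psi[F](\vec\bG(m+1))\vt\vec\bG(m)=x\big]=\Psi[WF](x)$.
\end{lem}

\begin{proof}
Let $x^\uparrow$ be the running maximum of $x$, let $e_i$ be the unit vectors, and put $U_i\Phi(x)=\Phi((x+e_i)^\uparrow)$.
Consider functions on $\W_N$ that vanish for large $x_N$, as $\Psi[F]$ does by \eqref{Va}. On these the transition operator is
$\mathsf T=(1-q)^N(1-qU_1)^{-1}\cdots(1-qU_N)^{-1}$, and the geometric series terminate at each point. Hence
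\[
\mathsf T^{-1}\Phi(x)=(1-q)^{-N}\sum_{e\in\{0,1\}^N}(-q)^{e_1+\cdots+e_N}\,\Phi((x+e)^\uparrow).
\]
If $x_i=x_{i+1}+1$, then $\Psi[F](x+e_{i+1})=\Psi[F](x)$, because by Pascal's rule the difference has two equal rows.
Applying this from left to right gives $\Psi[F]((x+e)^\uparrow)=\Psi[F](x+e)$. Since $u_F(n,y+1)=u_{F/(1-z)}(n,y)$, multilinearity gives
$\mathsf T^{-1}\Psi[F]=\Psi[F/W]$. Now replace $F$ by $WF$.
\end{proof}

\subsection{Pinning a window}\label{sec:pin}
Fix a large integer $b\geq\max_k g_k(n_k^+)$. Let $\V$ be the space of functions $P(z)(1-q-z)^{-m_p}$ with $P$ a polynomial of degree at most
$m_p+N+b$. Let $\V_k=W^{-m_k}\V$. It consists of the functions of degree at most $N+b$ with poles of order at most $m_p-m_k$ at $1-q$
and at most $m_k$ at $1$.

Consider one window and drop its index $k$. Write $a^\pm=g(n^\pm)$, and let $\pi_0,\ldots,\pi_d$ be the vertices of its lattice path. Thus
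$\pi_0=(n^--1,a^-)$, $\pi_1=(n^-,a^-)$ and $\pi_d=(n^+,a^+)$. Comparing degrees gives
\[
\V_k=\vlo\oplus\vmid\oplus\vhi.
\]
Here $\vlo$ consists of the elements of degree at most $|\pi_0|$. The space $\vmid$ consists of the polynomial multiples of $M_{\pi_1}$ of degree
at most $|\pi_d|$, and $\vhi$ of the polynomial multiples of $(1-z)M_{\pi_d}$ in $\V_k$. Let $\Pi_{\rm lo}$ and $\Pi_{\rm hi}$ be the
projections onto the outer summands. For $n^-\leq n\leq n^+$ put
\[
Y_n=M_{(n,g(n))}\in\vmid,\qquad\varphi_n(F)=u_F(n-1,g(n)).
\]
By \eqref{Va}--\eqref{Vc}, each $\varphi_n$ vanishes on $\vlo\oplus\vhi$. Also $\varphi_n(Y_n)=1$, and $\varphi_j(Y_n)=0$ for $j>n$. Define
\begin{equation}\label{O}
\sO F=\theta\,\Pi_{\rm lo}F+\Pi_{\rm hi}F+\theta\eps\,\varphi_{n^-}(F)\,Y_{n^+}-\lambda\sum_{n^-\leq n<n^+}\varphi_{n+1}(F)\,Y_n.
\end{equation}

\begin{lem}\label{lem:pin}
For $x\in\W_N$, the coefficient of $\theta^{n^-}\eps\,\lambda^{n^+-n^-}$ in $\Psi[\sO F](x)$ equals $\Psi[F](x)$ if $x_n=g(n)$ for all
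$n\in[n^-,n^+]$. Otherwise it is zero.
\end{lem}

\begin{proof}
Since $\Psi$ is multilinear and alternating, the coefficient is a linear combination of determinants $\Psi[\phi](x)$ with
$\phi_s\in\vlo$ for $s<n^-$, $\phi_s=Y_s$ for $n^-\leq s\leq n^+$, and $\phi_s\in\vhi$ for $s>n^+$. Let $n\in[n^-,n^+]$.
If $x_n>g(n)$, the entries with $j\geq n\geq s$ vanish by \eqref{Va}. If $x_n<g(n)$, those with $j\leq n\leq s$ vanish by \eqref{Vb}.
In both cases the dimensions of the zero block add up to $N+1$, so the determinant is zero.

Suppose that $x=g$ on the window, and compare the rows of $\Psi[\sO F](x)$ with those of $\Psi[F](x)$.
The rows $j>n^+$ agree, because their functionals vanish on $\vlo\oplus\vmid$.
The window rows are obtained from $\varphi_{n^-}(F),\ldots,\varphi_{n^+}(F)$ by a cyclic shift, multiplication by the coefficients in \eqref{O},
and the unitriangular matrix $[\varphi_j(Y_n)]$. This transformation has determinant $\theta\eps\lambda^{n^+-n^-}$.

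For $j<n^-$ we have $x_j\leq a^-$. On $\vmid\oplus\vhi$ the functional of row $j$ is zero if $x_j<a^-$, by \eqref{Vb}. It equals $\varphi_{n^-}$ if
$x_j=a^-$, by Pascal's rule. As $\sO F-\theta F$ lies in this subspace, row $j$ is $\theta$ times the old row plus a combination of
the $\varphi_n(F)$. Altogether $\Psi[\sO F](x)=\theta^{n^-}\eps\lambda^{n^+-n^-}\Psi[F](x)$.
\end{proof}

From now on we transport each $\sO_k$ from $\V_k$ to $\V$ by multiplication by $W^{m_k}$, and we do the same for the operators of $\S$\ref{sec:paths}.
Let $f_s=-W^{m_p}M_{(s-1,b+1)}$ for $1\leq s\leq N$, and let $\U\subset\V$ be their span. By \eqref{Va}--\eqref{Vc},
$\Psi[W^{-m_p}f](x)$ is the indicator of $x_N\leq b$. Define
\[
\Lambda:\V\to\U,\qquad\Lambda F=\sum_{j=1}^Nu_F(j-1,\bG(0,j))\,f_j.
\]
Let $Pr_b$ be the probability \eqref{pinned} with the extra condition $\bG(m_p,N)\leq b$. Applying Lemmas \ref{lem:pin} and \ref{lem:markov}
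alternately, from time $m_p$ down to time $0$, gives
\begin{equation}\label{finite}
Pr_b=\Big[\prod_{k=1}^p\theta_k^{n_k^-}\eps_k\lambda_k^{n_k^+-n_k^-}\Big]\det\big(\Lambda\sO_1\cdots\sO_p|_\U\big).
\end{equation}
The bracket denotes extraction of a coefficient.

\section{Scattering: representation as a Fredholm determinant}

\subsection{Lattice paths and contour integrals}\label{sec:paths}
We return to a single window. Let $v$ and $v'$ lie on the anti-diagonals through $\pi_0$ and $\pi_d$, respectively.
Let $E(v,v')$ be the number of up-right paths from $v$ to $v'$. Among them, let $Q^+(v,v')$ count those strictly above $\pi$ at
times $1,\ldots,d$, and let $Q^-(v,v')$ count those strictly below $\pi$ at times $0,\ldots,d-1$. Set
\[
Q=\theta^{-1}Q^++Q^-+\eps\,\mathbf 1_{\{(v,v')=(\pi_0,\pi_d)\}}.
\]
Taylor expansion in the variable $z/(1-z)$ shows that $F=\sum_{|v'|=|\pi_d|}\alpha_F(v')M_{v'}$ near $z=0$. For $z$ near $0$, define
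\begin{equation}\label{AB}
\sA F=\sum_{v,v'}\alpha_F(v)\,(E-Q)(v,v')\,M_{v'},\qquad
\sB F=-\sum_{v,v'}\beta_F(v)\,(E-\theta Q)(v,v')\,M_{v'}.
\end{equation}

To sum these series, let $X=(X_0,\ldots,X_d)$ be an up-right path from the origin. Let $\Delta_i$ be the second coordinate of
$\pi_i-\pi_0-X_i$, and put
\[
j^-=\min_{0\leq i<d}\Delta_i\leq0,\qquad j^+=1+\max_{1\leq i\leq d}\Delta_i\geq 0.
\]
The translate of $X$ starting at $\pi_0+(-j,j)$ is counted by $Q^+$ exactly when $j\geq j^+$, and by $Q^-$ exactly when $j<j^-$. Define
\begin{equation}\label{chid}
\mathsf X^\pm(\zeta,z)=\sum_XM_{X_d}(z)\left(\frac{\zeta(1-z)}{z(1-\zeta)}\right)^{j^\pm},\qquad
s(\zeta,z)=\frac{\mathsf X^-(\zeta,z)-\theta^{-1}\mathsf X^+(\zeta,z)}{z-\zeta}-\eps\,\frac{M_{\pi_d-\pi_1}(z)}{1-\zeta}.
\end{equation}
For each $X$ the sum over $j$ in \eqref{AB} is geometric, with ratio $\zeta(1-z)/(z(1-\zeta))$. Evaluating it gives
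\begin{equation}\label{ABint}
\sA F(z)=\oint_{\gamma^-}\frac{M_{\pi_1}(z)}{M_{\pi_1}(\zeta)}\,s(\zeta,z)F(\zeta)\,d\zeta,\qquad
\sB F(z)=\oint_{\gamma^+}\frac{M_{\pi_1}(z)}{M_{\pi_1}(\zeta)}\,\theta s(\zeta,z)F(\zeta)\,d\zeta,
\end{equation}
for $z$ outside the contour. Note that $\sB$ also makes sense at $\theta=0$. We record two properties.

(P1) Translates with $j^-\leq j<j^+$ meet $\pi$ at a positive time, so $M_{v'}\in\vmid$ for their endpoints $v'$.
Hence, as a function of $z$, the kernel of $\sA$ is
\[
(1-\theta^{-1})\frac{M_{\pi_1}(z)}{M_{\pi_1}(\zeta)(z-\zeta)}
\]
plus an element of $\vmid$. In particular $\sA$ and $\sB$ map $\V_k$ to itself. Modulo $\vmid$ we have $\sA=(1-\theta^{-1})\mathsf P$, where
$\mathsf PF$ is $M_{\pi_1}$ times the principal part of $F/M_{\pi_1}$ at $0$. The map $\mathsf P$ is a projection of rank $n^-$ with range in $\vlo$.

(P2) If $v=(n,y)$ has $n\geq n^+$, then $(E-Q)(v,\cdot)=0$. So $\sA F$ depends only on $F$ modulo $z^{n^+}$.
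If $y>a^+$, then $(E-\theta Q)(v,\cdot)=0$. So $\sB$ vanishes on polynomials divisible by $(1-z)^{a^++1}$.

Let $\Y$ be the span of the $Y_n$ with $n^-\leq n<n^+$. Let $\Pi_\Y$ be a projection onto $\Y$ that vanishes on $\vlo$, $\vhi$ and $Y_{n^+}$.
Define two linear maps from $\V_k\oplus\V_k$ to $\V_k$:
\[
\cE(\tF,F)=(1-\Pi_\Y)\tF-\sO|_{\lambda=1}F,\qquad\cE'(\tF,F)=\tF-F-\sA\tF-\sB F.
\]

\begin{lem}\label{lem:scatter}
We have $\cE'=\mathsf C\cE$ for a linear map $\mathsf C$ of $\V_k$ with $\det\mathsf C=\theta^{-n^-}$.
\end{lem}

\begin{proof}
\emph{Step 1: $\cE'$ vanishes on the kernel of $\cE$.} The equation $\cE(\tF,F)=0$ means that
\begin{equation}\label{relation}
\varphi_n(F)=0\ \text{ for } n^-<n\leq n^+,\qquad
\tF\in\theta\,\Pi_{\rm lo}F+\Pi_{\rm hi}F+\theta\eps\,\varphi_{n^-}(F)Y_{n^+}+\Y.
\end{equation}
In particular $\tF-\theta F$ is a polynomial divisible by $M_{\pi_1}$. So $\alpha_{\tF}=\theta\alpha_F$ at points with $n<n^-$, and
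$\beta_{\tF}=\theta\beta_F$ at points with $y<a^-$. Put $D=\theta\beta_F-\alpha_{\tF}$. On the anti-diagonal through $\pi_0$ it follows that
\[
u_F=\theta^{-1}D\ \text{ weakly above }\pi_0,\qquad u_{\tF}=D\ \text{ strictly below }\pi_0.
\]

Let $1\leq i<d$. If $\pi$ leaves $\pi_i$ horizontally, then $u_F(\pi_i)=0$ by \eqref{relation}. If it leaves vertically, then $u_{\tF}(\pi_i)=0$,
since by \eqref{Va} and \eqref{Vb} this functional vanishes on $\vlo$, on $\vhi$ and on every $Y_n$.
An up-right path can step from $\pi_i$ into the region above $\pi$ only in the first case, and into the region below only in the second.
Iterating Pascal's rule therefore gives, on the anti-diagonal through $\pi_d$,
\[
u_F(v')=\theta^{-1}\sum_vD(v)Q^+(v,v')\ \text{ above }\pi_d,\qquad
u_{\tF}(v')=\sum_vD(v)Q^-(v,v')\ \text{ below }\pi_d.
\]
At $v'=\pi_d$ the second formula acquires the extra term
$u_{\tF}(\pi_{d-1})=\varphi_{n^+}(\tF)=\theta\eps\,\varphi_{n^-}(F)=\eps D(\pi_0)$.

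Since $\deg(\tF-F)\leq|\pi_d|$, the functions $u_F$ and $u_{\tF}$ agree on this anti-diagonal. So both equal $\sum_vD(v)Q(v,v')$ at all of its points. Hence
\[
\alpha_{\tF-F}(v')=\alpha_{\tF}(v')-\beta_F(v')+u_F(v')
=\sum_v\alpha_{\tF}(v)(E-Q)(v,v')-\sum_v\beta_F(v)(E-\theta Q)(v,v').
\]
By \eqref{AB} this says $\tF-F=\sA\tF+\sB F$.

\emph{Step 2: the determinant.} Let $\mathcal I_0$ and $\mathcal I_1$ consist of the elements of $\vmid$ divisible by $z^{n^+}$ and by $(1-z)^{a^++1}$,
respectively. Then $\vmid=\mathcal I_0\oplus\mathcal I_1$. Restrict $\cE$ and $\cE'$ to the pairs with $\tF\in\vlo\oplus\mathcal I_0\oplus\vhi$ and
$F\in\mathcal I_1$, and identify such a pair with $\tF-F\in\V_k$.

By (P2) the restriction of $\cE'$ is the identity on $\vmid\oplus\vhi$. By (P1) it acts on $\vlo$ as $1-(1-\theta^{-1})\mathsf P$ modulo $\vmid$.
Its determinant is thus $\theta^{-n^-}$.

The restriction of $\cE$ is the identity on $\vlo\oplus\vhi$, and it is $1-\Pi_\Y$ on $\mathcal I_0$. The space $\mathcal I_1$ has the basis
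$\tilde Y_n=M_{(n,a^++1)}$, $n^-\leq n<n^+$. By \eqref{Vb} and \eqref{Vc}, $\tilde Y_n$ is sent to
\[
-\sum_{n^-\leq j<n^+}\varphi_{j+1}(\tilde Y_n)Y_j\ \in\ Y_n+\operatorname{span}\{Y_j:n<j<n^+\}.
\]
These images span $\Y$, so column operations remove $\Pi_\Y$. Modulo $\mathcal I_0$, the $Y_n$ and the $\tilde Y_n$ are related by a unitriangular matrix,
since both are $z^n+O(z^{n+1})$. The determinant of the restriction is therefore $1$.

In particular $\cE$ is onto. Step 1 now gives $\cE'=\mathsf C\cE$, and the two determinants give $\det\mathsf C=\theta^{-n^-}$.
\end{proof}

Next we treat the initial profile. Let $\sB_0$ be the operator $\sB$ of window $0$ at $\theta=\eps=0$. For $F$ analytic at $0$, let $\Pi_\U F$ be the element
of $\U$ that agrees with $F$ modulo $z^N$.

\begin{lem}\label{lem:initial}
We have $\Lambda=\mathsf C_0\,\Pi_\U(1+\sB_0)$, where $\mathsf C_0$ is a linear map of $\U$ with determinant $1$.
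\end{lem}

\begin{proof}
Let $\tF=F+\sB_0F$. Since $\pi_0=(-1,a^-)$, we have $\alpha_F(v)=0$ for $v$ weakly above $\pi_0$. So for $|v'|=|\pi_d|$,
\[
-\alpha_{\tF}(v')=u_F(v')-\sum_vu_F(v)Q^+(v,v').
\]
Let $v'$ have first coordinate $n$ with $0\leq n<n^+$. By Pascal's rule, as in Step 1 above, the right side is $\varphi_{n+1}(F)$ plus a combination of
$\varphi_1(F),\ldots,\varphi_n(F)$.

Weakly below $\pi_d$ we have $Q^+=0$, so $\alpha_{\sB_0F}=-\beta_F$ there. Pascal's rule extends this to the points $(n,a^+)$ with $n\geq n^+$.
At those points $-\alpha_{\tF}=u_F$.

Thus the numbers $u_F(j-1,\bG(0,j))$, $1\leq j\leq N$, are a unitriangular transform of numbers $-\alpha_{\tF}(n,y_n)$, $0\leq n<N$.
These are in turn a unitriangular transform of the first $N$ Taylor coefficients of $-\tF$. The same is true of the coordinates of $\Pi_\U\tF$ in the basis $f_s$.
\end{proof}

\subsection{Fredholm determinant form}
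Let
\[
G(z\vt n,m,a)=\frac{M_{(n,a)}(z)W(z)^m}{M_{(n,a)}(w_c)W(w_c)^m},\qquad\Gamma_k(z)=G(z\vt n_k^-,m_k,g_k(n_k^-)).
\]
Take disjoint contours $\gamma_1^-,\ldots,\gamma_p^-$ around $0$, each enclosing the previous one. Take disjoint contours
$\gamma_0^+,\ldots,\gamma_{p-1}^+$ around $1-q$ and $1$, each enclosing the next one. The interiors of $\gamma_p^-$ and $\gamma_0^+$ should be disjoint.
Let $s_l$ be the function \eqref{chid} of window $l$, with $\theta_0=\eps_0=0$ and $\theta_p^{-1}=0$. For $\zeta\in\gamma_l^-$, set
\begin{equation}\label{Kd}
K_{\rm d}(z,\zeta)=\frac{\Gamma_l(z)}{\Gamma_k(z)}\,s_l(\zeta,z)\times
\begin{cases}-1,& z\in\gamma_k^-,\ l<k,\\ +1,& z\in\gamma_k^+,\ l>k,\end{cases}
\end{equation}
and zero otherwise. For $\zeta\in\gamma_l^+$ use the same formula with $\theta_ls_l$ in place of $s_l$.

\begin{thm}\label{thm:2}
For all $0=m_0<m_1<\cdots<m_p$ and all windows, the probability \eqref{pinned} is
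\[
Pr=\oint\frac{d\theta_1}{\theta_1}\cdots\oint\frac{d\theta_{p-1}}{\theta_{p-1}}\;\partial_{\eps_1}\cdots\partial_{\eps_p}\det(I-K_{\rm d}).
\]
\end{thm}

\begin{proof}
\emph{Step 1: a finite system.} Keep $\theta_p$ as a variable for now. For linear maps $\mathcal D_k:\V\oplus\V\to\V$, let $\mathrm{Det}(\mathcal D)$ be the determinant of the map
\[
(F_0,\ldots,F_p)\mapsto\big(\mathcal D_1(F_0,F_1),\ldots,\mathcal D_p(F_{p-1},F_p),\Lambda F_0\big)
\]
of $\V^p\oplus\U$. For $\mathcal D_k(\tF,F)=\tF-\sO_kF$, taking a Schur complement gives the determinant in \eqref{finite}.
That determinant has degree at most $\dim\Y_k=n_k^+-n_k^-$ in $\lambda_k$.

Multiply $\mathcal D_k$ on the left by $1-\Pi_{\Y_k}+\lambda_k^{-1}\Pi_{\Y_k}$ and let $\lambda_k\to\infty$. This extracts the top coefficient in $\lambda_k$, and it turns
$\mathcal D_k$ into $\cE_k$. By Lemma \ref{lem:scatter},
\begin{equation}\label{coef}
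Pr_b=\Big[\prod_{k=1}^p\theta_k^{n_k^-}\eps_k\Big]\mathrm{Det}(\cE)=\Big[\prod_{k=1}^p\theta_k^0\,\eps_k\Big]\mathrm{Det}(\cE').
\end{equation}

\emph{Step 2: row operations.} By Lemma \ref{lem:initial} we may replace $\Lambda$ by $\Pi_\U(1+\sB_0)$. Pass to the variables $J_k=F_{k-1}-F_k$ for $1\leq k\leq p$ and
$J_{p+1}=F_p$. Adjoin a variable $J_0\in\V$ together with the row $J_0-\sB_0F_0$. None of this changes the determinant, and the rows become
\[
J_0-\sB_0\sum_{l>0}J_l,\qquad J_k-\sA_k\sum_{l\geq k}J_l-\sB_k\sum_{l>k}J_l\quad(1\leq k\leq p),\qquad\Pi_\U\sum_{l\geq0}J_l.
\]
By (P2), $\sA_k=\sA_k\Pi_\U$. Add $\sA_k$ times the last row to row $k$, and put $\sA_{p+1}=\Pi_\U$. We obtain $\mathrm{Det}(\cE')=\det(I-\mathcal K)$, where
\[
\mathcal K_{kl}=-\sA_k\ \text{ for }l<k,\qquad\mathcal K_{kk}=0,\qquad\mathcal K_{kl}=\sB_k\ \text{ for }l>k.
\]

\emph{Step 3: contours.} Add contours $\gamma_{p+1}^-$ and $\gamma_p^+$, continuing the nesting. For now let the $\gamma_k^-$ be small circles about $0$, and the $\gamma_k^+$
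circles about $1$ of radius less than $r$. By \eqref{ABint}, $\sA_k$ and $\sB_k$ act on $\V$ by integration over $\gamma_k^-$ and $\gamma_k^+$, with kernels
$\Gamma_k(z)s_k(\zeta,z)/\Gamma_k(\zeta)$ and $\theta_k$ times this. The operator $\sA_{p+1}$ has the kernel
\begin{equation}\label{terminal}
\frac{G(z\vt N,m_p,b+1)}{G(\zeta\vt N,m_p,b+1)\,(z-\zeta)}.
\end{equation}
Thus $\mathcal K=\mathsf S\mathsf R$. Here $\mathsf R$ sends $(J_l)$ to the functions $-\sum_{l<k}J_l$ on $\gamma_k^-$ and $\sum_{l>k}J_l$ on $\gamma_k^+$, and $\mathsf S$ performs the integrations.

The product $\mathsf R\mathsf S$ is an integral operator with a smooth kernel on the union of the circles, so it is trace class. It preserves the finite-dimensional space $\mathcal H_0$ of functions
that agree on each circle with an element of $\V$. On $\mathcal H_0$ we have $\det(I-\mathsf R\mathsf S)=\det(I-\mathcal K)$.

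We claim that $\mathsf R\mathsf S$ is nilpotent modulo $\mathcal H_0$, so that the full Fredholm determinant has the same value. A block from one $\gamma^-$ to another raises the index, and a block
from one $\gamma^+$ to another lowers it. So every nonzero product of $2p+3$ blocks contains, before its last step, a block from some $\gamma^+$ to some $\gamma_k^-$.
By (P1), the output of that block is analytic inside $\gamma_k^-$. By (P2), $\sA_k$ then sends it into $\V$. This proves the claim.

\emph{Step 4: the limit $b\to\infty$.} The kernel \eqref{terminal} is evaluated only at points $z$ of the circles $\gamma_k^+$, where $|1-z|<|1-\zeta|$. So it tends to zero uniformly,
while the other blocks do not depend on $b$. In the limit the columns indexed by $\gamma_{p+1}^-$ and the rows indexed by $\gamma_p^+$ vanish, and these two contours can be deleted.

The remaining kernel is affine in $\theta_p^{-1}$. So the constant term in $\theta_p$ required by \eqref{coef} is found by setting $\theta_p^{-1}=0$.
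Conjugation by $\Gamma_k$ on $\gamma_k^\pm$ gives $K_{\rm d}$, whose determinant is affine in each $\eps_k$. Since $Pr_b\to Pr$, the formula follows for circles.
Cauchy's theorem, applied to each term of the Fredholm series, extends it to general contours.
\end{proof}

\section{Asymptotics: the local limit under KPZ scaling}

We assume the hypotheses of Theorem \ref{thm:1}(i) and take $h_k=\bar g_k$ in Definition \ref{def:K}. The constants $C,c>0$ depend only on $q,p,R$.
We change variables by
\[
z=w_c+rw/\sigma,\qquad\zeta=w_c+rw'/\sigma.
\]

\subsection{Preparation}
Let $\phi_1$, $\phi_2$ and $\phi_3$ be $\log G(z\vt n,m,a)$ for $(n,m,a)=(0,0,1)$, $(1,0,c_2/2)$ and $(1,1,c_2)$, respectively. Then
\begin{equation}\label{logG}
\log G(z\vt n,m,a)=m\phi_3+(n-m)\phi_2+\big(a-c_2(n+m)/2\big)\phi_1.
\end{equation}
Taylor expansion at $w_c$ gives, for $|w|\leq cT^{1/3}$,
\begin{equation}\label{taylor}
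\begin{gathered}
\sigma\phi_1=-w+O(T^{-1/3}|w|^2),\qquad 2c_1T^{2/3}\phi_2=-w^2+O(T^{-1/3}|w|^3),\\
T\phi_3=w^3/3+O(T^{-1/3}|w|^4).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:contours}
For large $T$, the contours of Theorem \ref{thm:2} can be chosen in a fixed compact subset of $\C\setminus\{0,1-q,1\}$ with the following properties in the variable $w$.
They have length $O(T^{1/3})$ and mutual distances at least $c$. They coincide with the $\Sigma_k^\pm$ in a disc $|w|\leq\delta T^{1/3}$, for some fixed $\delta>0$. Finally,
\[
T\re\phi_3\geq c|w|^3-C\ \text{ on }\gamma_k^-,\qquad T\re\phi_3\leq-c|w|^3+C\ \text{ on }\gamma_k^+.
\]
\end{lem}

\begin{proof}
Fix a small $\delta_0>0$. For $\gamma_k^-$, follow the two rays of $\Sigma_k^-$ until they first meet the circle $|z|=w_c-\delta_0+k/\sigma$, and close the contour along that circle.
For $\gamma_k^+$, do the same with $\Sigma_k^+$ and the circle $|1-z|=r-\delta_0-k/\sigma$. The geometric claims and the orientations are clear.
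On the rays the inequalities follow from \eqref{taylor} if $\delta_0$ is small. It remains to check monotonicity along the arcs. Put $\tau=1-\cos\vartheta$.

For $z=\varrho e^{\mathrm i\vartheta}$ with $\varrho<w_c$, up to a constant,
\[
2\re\phi_3=\frac{1+r}{1-r}\log\big((1-\varrho)^2+2\varrho\tau\big)-\log\big((1-q-\varrho)^2+2\varrho(1-q)\tau\big).
\]
This increases with $\tau$, because $1-q-\varrho>(1-r)(1-\varrho)$ and $1-q>(1-r)^2$.

For $1-z=\varrho e^{\mathrm i\vartheta}$ with $q<\varrho<r$, up to a constant,
\[
2\re\phi_3=\log\big((1-\varrho)^2+2\varrho\tau\big)-\log\big((\varrho-q)^2+2\varrho q\tau\big).
\]
This decreases with $\tau$, because $\varrho-q<r(1-\varrho)$.

So the values at the ends of the rays, which are of order $\pm T$, bound $T\re\phi_3$ on the arcs. There $|w|=O(T^{1/3})$.
\end{proof}

On these contours we also have $|\sigma\re\phi_1|\leq C|w|$ and $|T^{2/3}\re\phi_2|\leq C|w|^2$.

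\subsection{Convergence of the determinant}
In $K_{\rm d}$ replace $\eps_k$ by $\eps_k\sigma/\mathsf p(g_k)$, and let $K_T(w,w')=(r/\sigma)K_{\rm d}(z,\zeta)$. By Theorem \ref{thm:2},
\begin{equation}\label{ratio}
\frac{\sigma^p\,Pr}{\mathsf p(g_1)\cdots\mathsf p(g_p)}
=\oint\frac{d\theta_1}{\theta_1}\cdots\oint\frac{d\theta_{p-1}}{\theta_{p-1}}\;\partial_{\eps_1}\cdots\partial_{\eps_p}\det(I-K_T).
\end{equation}
The kernel $K_T$ has the form \eqref{K}, with $\G_k$, $\chi_l^\pm$ and $b_l$ replaced by
\[
\Gamma_k(z),\qquad\mathsf X_l^\pm(\zeta,z),\qquad\frac{r}{1-\zeta}\,G\big(z\vt n_l^+-n_l^-,0,g_l(n_l^+)-g_l(n_l^-)\big).
\]
Put $\eta=T^{-1/3}\log T$ and $H(w,w')=C\exp\{-c|w|^3+C|w|^2+C|w'|^2\}$.

\begin{lem}\label{lem:kernel}
Suppose $|\theta_k|=1$ for $0<k<p$ and $|\eps_k|\leq1$. Then $|K_T|\leq H$ and $|K|\leq H$ on their respective contours. Moreover
$|K_T-K|\leq\eta H$ when $|w|,|w'|\leq\delta T^{1/3}$.
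\end{lem}

\begin{proof}
We compare the factors one at a time, using
\begin{equation}\label{expineq}
|e^Z-e^{Z'}|\leq|Z-Z'|\,(|e^Z|+|e^{Z'}|).
\end{equation}
The factors $1/(w-w')$ are bounded.

For the pairs $(k,l)$ occurring in \eqref{K}, Lemma \ref{lem:contours} and \eqref{logG} give
$|\Gamma_l/\Gamma_k|\leq Ce^{-c|w|^3+C|w|^2}$, because $|t_k-t_l|\geq1/R$. The same bound holds for $\G_l/\G_k$.
In the disc their logarithms differ by $O(T^{-1/3}(1+|w|)^4)$, by \eqref{taylor}. Likewise $b_l$ and its replacement are at most $Ce^{C|w|^2}$, and
in the disc their logarithms differ by $O(T^{-1/3}(1+|w|+|w'|)^3)$.

It remains to compare $\mathsf X^\pm$ with $\chi^\pm$. We drop the window index. Let $X$ be the random up-right path with $d$ independent steps, each horizontal with probability $w_c$.
A given path then has probability $M_{X_d}(w_c)$. Let $\bar X$ be the image of $X$ under the linear part of \eqref{scaling}, a function on $[0,L]$.
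One step takes time $(1-r)/(2c_1T^{2/3})$, and its height has mean zero and variance $r/((1-r)\sigma^2)$. The ratio of variance to time is $2$.

Let $\nu$ be the number of horizontal steps of $X$, and let $\phi_0=\log G(\,\cdot\vt1,0,-1)=\phi_2-\phi_1/(1-r)$. Then $\mathsf X^\pm=\E e^{Z_T}$ with
\[
Z_T=\nu\,\phi_2(z)+\sigma\bar X(L)\,\phi_1(z)+j^\pm\big(\phi_0(\zeta)-\phi_0(z)\big).
\]
Here $\nu=2c_1T^{2/3}L-(1-r)\sigma\bar X(L)\leq CT^{2/3}$. Also $j^+/((1-r)\sigma)$ and $j^-/((1-r)\sigma)$ are within $O(T^{-1/3})$ of the maximum and the minimum of
$\hat h-\bar X$. Therefore, on the whole contours,
\[
\re Z_T\leq C|w|^2+C(|w|+|w'|)(1+\|\bar X\|_\infty).
\]
The inequalities of Doob and Hoeffding give $\E e^{y\|\bar X\|_\infty}\leq Ce^{Cy^2}$ for all $y\geq0$. So $\|e^{Z_T}\|_{L^2}\leq Ce^{C(|w|^2+|w'|^2)}$.
The same holds for the exponent $Z$ in the definition of $\chi^\pm$.

We now use the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}. A centred walk with $d$ bounded i.i.d.\ steps can be coupled to a Brownian motion of the same variance so that their
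maximal distance at integer times exceeds $C\log d+y$ with probability at most $Ce^{-cy}$. After rescaling, and bounding the Brownian oscillation between integer times, we get
\[
\E\|\bar X-B\|_\infty^2\leq C\eta^2.
\]
The maximum and minimum of $\hat h-f$ are $1$-Lipschitz functions of $f$ in the uniform norm, whatever $\hat h$ is. So in the disc, by \eqref{taylor},
\[
|Z_T-Z|\leq C(1+|w|+|w'|)^3\big(\|\bar X-B\|_\infty+T^{-1/3}(1+\|\bar X\|_\infty)\big).
\]
By \eqref{expineq} and the Cauchy-Schwarz inequality, $|\mathsf X^\pm-\chi^\pm|\leq C\eta\,e^{C(|w|^2+|w'|^2)}$. Multiplying the estimates for the factors proves the lemma.
\end{proof}

\paragraph{\textbf{Proof of Theorem \ref{thm:1}(i)}}
Extend $K_T$ and $K$ by zero to the union of both systems of contours. If $|w|$ or $|w'|$ exceeds $\delta T^{1/3}$, then decreasing $c$ and increasing $C$ in $H$ gains a factor smaller than $\eta$.
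So, with new constants, $|K_T-K|\leq\eta H$ everywhere.

The bound $H$ is a product of a function of $w$ and a function of $w'$, and $\int H(w,w)\,|dw|\leq C$. Exchange the rows of a minor one at a time and apply Hadamard's inequality. This gives
\[
|\det(I-K_T)-\det(I-K)|\leq\eta\sum_{n\geq1}\frac{n^{1+n/2}C^n}{n!}\leq C\eta.
\]
The derivatives in \eqref{rho} and \eqref{ratio} are finite differences over $\eps\in\{0,1\}^p$, so the claim follows. \qed

\subsection{Identification of the limit}

\paragraph{\textbf{Proof of Theorem \ref{thm:1}(ii)}}
Parametrize each $h_k$ linearly by $[0,1]$. By Brownian scaling, $K$ is continuous in the times, the intervals and the paths, with the uniform norm on the latter.
The bound $|K|\leq H$ used only that these data are bounded and that the times are separated. So the Fredholm series converges, and $\rho$ is continuous and bounded on such sets of data.
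Both $\rho$ and the law of $\mathcal L$ are invariant under translation in space, so we may assume that $I_0$ begins at $0$.

Take $m_k=\lfloor t_kT\rfloor$. Choose windows that converge to the $I_k$ in the usual coordinate $(n-m)/(2c_1T^{2/3})$, and write $\tilde g$ for a profile rescaled in that coordinate and
interpolated linearly. If $\tilde g$ converges uniformly to a continuous function, then $\bar g$ converges to the same function, since the two graphs are within $O(T^{-1/3})$ of each other.
By rounding and taking a running maximum, we can choose $g_0$ with $\tilde g_0\to h_0$.

We use the following theorem of Dauvergne and Vir\'ag \cite{DV}. Give the site $(m,n)$ the space coordinate $(n-m)/(2c_1T^{2/3})$ and the time coordinate $(m+n)/(2T)$.
Centre the last-passage time between two sites by $c_2T$ times their time difference, and divide by $\sigma$. Then the resulting process converges in law to $\mathcal L$,
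uniformly on compact sets of pairs with strictly ordered times.

Now $\bG(m,n)$ is the maximum over $1\leq i\leq\max\{n_0^+,1\}$ of $\bG(0,i)$ plus the last-passage time from $(1,i)$ to $(m,n)$. So the rescaled profiles on the $p$ windows converge jointly in law to
$\mathfrak h(\cdot,t_k)|_{I_k}$.

Let $\Phi$ be a bounded continuous function of $p$ paths that vanishes outside a bounded set. By part (i), its expectation for the rescaled profiles is
\[
\sum_{g_1,\ldots,g_p}\Phi(\tilde g_1,\ldots,\tilde g_p)\,\rho(\bar g_0;\bar g_1,\ldots,\bar g_p)\prod_{k=1}^p\frac{\mathsf p(g_k)}{\sigma}+O(\eta).
\]
The geometric steps have mean $c_2/2$ and variance $r/(1-r)^2=\sigma^2/(c_1T^{2/3})$. By Donsker's theorem and a Riemann sum over the starting heights, the sum converges to
$\int\Phi\,\rho\,d\mathsf W_{I_1}\cdots d\mathsf W_{I_p}$. This integral is therefore the expectation of $\Phi$ for the KPZ fixed point. Such functions $\Phi$ determine the law, and the proof is complete. \qed

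\end{document}
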